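\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\renewcommand{\d}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\be}{\mathbf e}
\newcommand{\beff}{\beta_{\mathrm{eff}}}
\newcommand{\CG}{C_{GFF}}
\newcommand{\Cm}{C_{mon}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
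\DeclareMathOperator{\Ran}{Ran}

\title[Sharp spin-wave correction and Coulomb's law]{Sharp spin-wave correction and Coulomb's law for Wilson loops in $U(1)$ lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine the effect of topological defects on Wilson loops in 4D $U(1)$ lattice gauge theory with Villain interaction at low temperature. For a large rectangular loop $\gamma$, we show that
\[
\E_\beta[W_\gamma]=\exp\Big(-\Big(\frac{\CG}{2\beta}+2\Cm e^{-\pi^2\beta}\big(1+O(e^{-\beta/3})\big)\Big)(|\gamma|+o(|\gamma|))\Big),
\]
with an explicit constant $\Cm$. This proves a prediction of Guth and identifies its prefactor. Garban and Sep\'ulveda had obtained a one-sided bound, with a correction of order $e^{-2\pi^2\beta}$.

We then fix a large $\beta$ and expand $\log\E_\beta[W_\gamma]$ up to $o(1)$. Apart from a perimeter term and a corner term, it is the Gaussian answer at an effective temperature. In particular, the static quark potential obeys Coulomb's law.
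\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context.}
The $U(1)$ theory on $\Z^4$ is the basic example of a lattice gauge theory with a continuous group and a deconfining transition. We consider the pure theory with Villain interaction. The notation for discrete forms is recalled in Section \ref{s.prelim}.

\begin{definition}
Let $\Lambda=\Lambda_j=[-j,j]^4\cap\Z^4$. The Villain gauge theory on $\Lambda$ with free boundary condition is the law on $1$-forms $\theta$ with values in $\R/2\pi\Z$ whose density is proportional to
\[
\prod_{p}\sum_{m\in\Z}\exp\Big(-\frac\beta2\big(\d\theta(p)+2\pi m\big)^2\Big),
\]
the product being over plaquettes. For the zero boundary condition, one imposes $\theta=0$ on the edges of $\partial\Lambda$. Expectations are denoted by $\E_{\beta,\Lambda}$.
\end{definition}

A \emph{loop} is a finitely supported, integer-valued, divergence-free $1$-form $\gamma$. Its length is $|\gamma|=\|\gamma\|_1$ and its Wilson observable is $W_\gamma=e^{i\ip{\theta}{\gamma}}$. With free boundary condition, $\E_{\beta,\Lambda_j}[W_\gamma]$ converges as $j\to\infty$ by Ginibre's inequality (see \cite{FS82} and \cite[Section 2.3]{GS}). We write $\E_\beta=\E_{\beta,\Z^4}$ for the limit.

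Guth \cite{Guth} and Fr\"ohlich and Spencer \cite{FS82} proved that Wilson loops follow a perimeter law when $\beta$ is large. The field splits into a Gaussian spin-wave and a gas of monopole loops, and the spin-wave alone gives the rate $\CG/(2\beta)$. Here
\[
\CG:=G_3(0)=\sum_{b\in E(\Z^3)}|\nabla G_3(b)|^2\approx0.2527,
\]
where $G_3$ is the kernel of $(-\Delta)^{-1}$ on $\Z^3$. (This is also the sum of the Green's function of $\Z^4$ along an axis.)

Call an $L\times H$ rectangle \emph{good} if $L^{3/4}\le H\le L^{4/3}$ and, when $\Lambda$ is finite, its distance to $\partial\Lambda$ exceeds $L$. Garban and Sep\'ulveda \cite{GS} proved that for all $\beta\ge1$ and all good rectangles,
\begin{equation}\label{e.GS}
|\E_{\beta,\Lambda}[W_\gamma]|\le\exp\Big(-\frac{\CG}{2\beta}\big(1+c\,\beta e^{-2\pi^2\beta}\big)(|\gamma|+o(|\gamma|))\Big).
\end{equation}
The lower bound of \cite{FS82} has the same form, with a correction that tends to $0$ as $\beta\to\infty$. Guth's prediction (\cite{Guth}, see \cite[Section 1.2]{GS}) is that the true correction is $e^{-\pi^2\beta+o(\beta)}$.

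\subsection{Main results.}
Let $G=(-\Delta)^{-1}$ be the Green operator of $\Lambda$, and let $h_\gamma^\Lambda:=\d G\gamma$ be the classical field of the loop. Its energy is $\|h^\Lambda_\gamma\|^2=\ip{\gamma}{G\gamma}$. Set $R_p:=1+\operatorname{dist}(p,\partial\Lambda)$, with $R_p=\infty$ on $\Z^4$. Our first result gives the monopole contribution to every loop, whatever its size and shape.

\begin{theorem}\label{t.sharp}
There exist $\beta_0,C<\infty$ such that the following holds for all $\beta\ge\beta_0$. Let $\Lambda$ be $\Z^4$ or a cube with free or zero boundary condition, let $\gamma$ be a loop in the interior of $\Lambda$, and let $h=h_\gamma^\Lambda$. Then
\begin{multline*}
\Big|\log\E_{\beta,\Lambda}[W_\gamma]+\frac{\|h\|^2}{2\beta}+2e^{-\pi^2\beta}\sum_p\big(1-\cos2\pi h(p)\big)\Big|\\
\le C\sum_p\big(e^{-(\pi^2+\frac13)\beta}+R_p^{-2}\big)\big(1-\cos2\pi h(p)\big).
\end{multline*}
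\end{theorem}

This yields Guth's prediction, with the constant
\[
\Cm:=\sum_{b\in E(\Z^3)}\big(1-\cos(2\pi\nabla G_3(b))\big)\approx4.7.
\]

\begin{corollary}\label{c.guth}
For $\beta\ge\beta_0$ and good rectangles,
\[
\E_{\beta,\Lambda}[W_\gamma]=\exp\Big(-\Big(\frac{\CG}{2\beta}+2\Cm e^{-\pi^2\beta}\big(1+O(e^{-\beta/3})\big)\Big)(|\gamma|+o(|\gamma|))\Big).
\]
Moreover, for all $\beta\ge1$, \eqref{e.GS} holds with $e^{-\pi^2\beta}$ in place of $e^{-2\pi^2\beta}$, for a smaller $c>0$.
\end{corollary}

These estimates do not show that the perimeter rate has a limit at fixed $\beta$. Nor do they see the interaction between distant parts of the loop, which is hidden in $o(|\gamma|)$. The next result settles both points. A \emph{polygon with $M$ corners} is a self-avoiding loop made of $M$ straight sides, consecutive sides being perpendicular. It need not be planar. It is \emph{$\ell$-regular} if non-consecutive sides are at distance at least $\ell$.

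\begin{theorem}\label{t.expansion}
For each $\eps\in(0,\frac12)$ and each $\beta\ge\beta_0(\eps)$, there are constants $\beff,\sigma,\kappa$, depending only on $\beta$, such that every $\ell$-regular polygon with $M$ corners satisfies
\begin{equation}\label{e.expansion}
-\log\E_\beta[W_\gamma]=\frac{\ip{\gamma}{G\gamma}}{2\beff}+\sigma|\gamma|+\kappa M+O_{\beta,\eps,M}\big(|\gamma|\,\ell^{-2+\eps}\big).
\end{equation}
Furthermore,
\begin{equation}\label{e.beff}
\frac1\beff=\frac1\beta+8\pi^2e^{-\pi^2\beta}\big(1+O(e^{-\beta/3})\big).
\end{equation}
The zero boundary condition gives the same infinite-volume Wilson loop expectations.
\end{theorem}

For the dilates of a fixed polygon, the error in \eqref{e.expansion} tends to $0$. The theorem thus gives an asymptotic equivalent of $\E_\beta[W_\gamma]$ itself.

\begin{corollary}\label{c.coulomb}
Let $\beta\ge\beta_0(\eps)$, let $\gamma_{L,H}$ be the $L\times H$ rectangle, and set $\mu:=\CG/(2\beff)+\sigma$.
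\begin{enumerate}
\item[i)] As $\min(L,H)\to\infty$,
\[
-\frac{\log\E_\beta[W_{\gamma_{L,H}}]}{|\gamma_{L,H}|}\longrightarrow\mu=\frac{\CG}{2\beta}+2\Cm e^{-\pi^2\beta}\big(1+O(e^{-\beta/3})\big).
\]
\item[ii)] The static quark potential exists and satisfies Coulomb's law:
\[
\lim_{H\to\infty}-\frac1H\log\E_\beta[W_{\gamma_{L,H}}]=2\mu-\frac1{4\pi\beff L}+O_{\beta,\eps}(L^{-2+\eps}).
\]
\end{enumerate}
\end{corollary}

\subsection{Links with previous works.}
\begin{enumerate}
\item The closest works are \cite{GS} and \cite{FS82}. To our knowledge, the two bounds recalled above were the best available. In \cite{GS} the exponent $\pi^2$ is reached for the free energy, as a one-sided bound, but not for Wilson loops. We use the decoupling proved there. The description by monopole loops goes back to \cite{BMK}. Turning this gas into a convex perturbation of a Gaussian field is the idea of \cite{FS82}.

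\item Dario and Wu \cite{DW} obtained the asymptotics of the two-point function of the Villain spin model in dimension $d\ge3$. They combine a cluster expansion with homogenization in the spirit of \cite{NS}, and they expect their method to extend to gauge theories. This possibility is also raised in \cite{GS}. Theorem \ref{t.expansion} is the gauge counterpart of their result and follows the same general plan, although our implementation is different and uses none of their estimates. Driver \cite{Driver} had studied the Gaussian limit of smooth observables, which do not include Wilson loops.

\item For the gauge group $\Z_2$, Wilson loops were computed to leading order by Chatterjee \cite{Cha}. The perimeter rate and the static potential were obtained by Forsstr\"om and Viklund \cite{FV}. In that model the defects have no long-range interaction.

\item Several of our tools come from the study of gradient fields. Couplings by Langevin dynamics are due to Funaki and Spohn \cite{FuS}. Weighted singular integral bounds were used to control third derivatives by Conlon and Spencer \cite{CS}; see also \cite{CD} for a dynamical approach to the dipole gas. Estimating a two-scale expansion with a Poincar\'e inequality is the method of \cite{GNO}.
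\end{enumerate}

\subsection{Idea of proof.}
\begin{enumerate}
\item We split the Coulomb interaction into a nearest-neighbour part and a remainder. The first is summed by a cluster expansion and the second is written as a Gaussian average. The split is chosen so that an elementary monopole loop pays more than half of its energy in the first part. Second-order terms are then much smaller than $e^{-\pi^2\beta}$, and this gives Theorem \ref{t.sharp}.
\item We realize the resulting field as the fixed point of a contraction. Its response to a change of the loop satisfies deterministic pointwise bounds.
\item We subtract from $-\log\E_\beta[W_\gamma]$ the Gaussian energy at $\beff$. In what remains, two edges at distance $r$ interact with strength at most $r^{-3+\eps}$, whereas the Coulomb interaction is $r^{-2}$. This decay is fast enough to leave only a perimeter term and a corner term.
\end{enumerate}

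\subsection{Organization of the paper.}
Section \ref{s.prelim} collects preliminaries. Sections \ref{s.potential} and \ref{s.dynamics} construct the effective potential and the dynamics. Theorem \ref{t.sharp} and Corollary \ref{c.guth} are proved in Section \ref{s.sharp}. Sections \ref{s.response} and \ref{s.eff} study the response and the effective temperature. Section \ref{s.final} proves Theorem \ref{t.expansion} and Corollary \ref{c.coulomb}.

\section{Preliminaries}\label{s.prelim}

\subsection{Discrete differential forms.}
We work on $\Z^4$, on a cube $\Lambda_j$, or on a torus $\T_N=(\Z/N\Z)^4$. The torus is only an auxiliary device, and on it we set $R_p:=N$.

Let $\Omega^k$ be the space of real $k$-forms. Under the zero boundary condition, these vanish on the cells contained in $\partial\Lambda$. Sums run over positively oriented cells, $\|\cdot\|$ is the $\ell^2$ norm, and $|p-p'|$ is the sup-distance between the centres of two cells. Let $\delta$ be the adjoint of the exterior derivative $\d$, and set
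\[
D:=-\Delta=\d\delta+\delta\d,\qquad G:=D^{-1},\qquad P:=\d G\delta,\qquad P^\perp:=\delta G\d .
\]
On the torus, $G$ is set to $0$ on constant forms. On $\Z^4$ and $\T_N$, $D$ acts componentwise as the scalar Laplacian, so $0\le D\le16$. The same bound holds in a cube, where $\d$ is a compression of the operator on $\Z^4$.

The operators $P$ and $P^\perp$ commute with $D$. They are the orthogonal projections of $\Omega^2$ on exact and coexact forms. Their sum is the identity, except that on the torus one must add the projection on constants. A loop can be written $\gamma=\delta\Sigma$, with $\Sigma$ an integer $2$-form supported in the bounding box of $\gamma$. Then $h_\gamma^\Lambda=P\Sigma$. We write $h_\gamma$ for $h_\gamma^{\Z^4}$.

\subsection{Green's function estimates.}
Set $g_a(p,p'):=(1+|p-p'|)^{-a}$ and $(g_a*u)(p):=\sum_{p'}g_a(p,p')u(p')$. On $\Z^4$, and on $\T_N$ uniformly in $N$, we have the classical bounds
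\begin{align}
|\nabla^kG|&\le Cg_{2+k}&&(k=1,2,3),\label{e.green}\\
g_a*g_b&\le C_{a,b}\,g_{a+b-4}&&(a,b<4<a+b).\label{e.conv}
\end{align}
For \eqref{e.green} on the torus, decompose the symbol dyadically and use Poisson summation. We shall also use $G_3(Le_1)=(4\pi L)^{-1}+O(L^{-3})$; see \cite{LL}.

\begin{lemma}\label{l.local}
Let $T=(1-D/16)^kP^\perp$ with $k\in\{0,1,2\}$. The form $T^{\Z^4}\1_p$ has norm at most $Cr^{-2}$ outside the ball of radius $r$ around $p$. If $\Lambda$ is a cube or a torus, then
\[
\|T^\Lambda\1_p-T^{\Z^4}\1_p\|\le CR_p^{-2}.
\]
Here forms on a cube are extended by $0$, and the torus is identified with a fundamental domain centred at $p$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{e.green}. For the second, we may assume that $R_p$ is large. On $\Z^4$ we have $\1_p=\d(\delta G\1_p)+\delta(\d G\1_p)$. Multiply the two forms in brackets by a smooth cutoff supported within distance $R_p/8$ of $p$. By \eqref{e.green}, this gives $\1_p=\d a+\delta b+u$, with $a,b,u$ supported within distance $R_p/4$ of $p$ and $\|u\|\le CR_p^{-2}$.

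Both in $\Lambda$ and in $\Z^4$, we then have $T\1_p=(1-D/16)^k\delta b+Tu$. The first term is the same in the two cases, and $\|T\|\le1$.
\end{proof}

\subsection{The field of a large loop.}

\begin{lemma}\label{l.field}
Let $\gamma$ be an $\ell$-regular polygon with $M$ corners. The plaquettes at distance more than $r$ from $\gamma$ contribute at most $C_M|\gamma|/r$ to $\|h_\gamma\|^2$. As $\ell\to\infty$ with $M$ fixed,
\[
\|h_\gamma\|^2=\CG|\gamma|+o(|\gamma|),\qquad\sum_p\big(1-\cos2\pi h_\gamma(p)\big)=\Cm|\gamma|+o(|\gamma|).
\]
\end{lemma}

\begin{proof}
By \eqref{e.green}, a side of length $L$ creates at distance $r\ge1$ a field of size at most $C\min(r^{-2},Lr^{-3})$. Summing over dyadic distances gives the first claim.

Since $\sum_{k}G(ke_1+y)=G_3(y)$, an infinite line in direction $e_1$ creates the field $\pm\nabla G_3(b)$ on the plaquettes spanned by $e_1$ and an edge $b$ of $\Z^3$, and no field on the other plaquettes. Within distance $r$ of $\gamma$ and at distance more than $r'$ from the corners, $h_\gamma$ differs from such a field by $O_M(r'^{-2})$, provided $r\ll r'\ll\ell$. Let $\ell$, then $r'$, then $r$ tend to infinity.
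\end{proof}

\section{The effective potential of the monopole gas}\label{s.potential}

\subsection{Splitting the Coulomb interaction.}
Let $\Lambda$ be a cube and $h=h_\gamma^\Lambda$. Every closed integer $3$-form $q$ can be written $q=\d n_q$, with $n_q$ an integer $2$-form that is unique up to $\d$ of an integer $1$-form. The decoupling of \cite[Section 5]{GS} states that, for both boundary conditions,
\begin{equation}\label{e.decoupling}
\E_{\beta,\Lambda}[W_\gamma]=e^{-\frac{\|h\|^2}{2\beta}}\ \frac{\sum_qe^{-2\pi^2\beta\ip q{Gq}}\,e^{2\pi i\ip{n_q}h}}{\sum_qe^{-2\pi^2\beta\ip q{Gq}}},
\end{equation}
where the sums run over closed integer $3$-forms.

Call $x\in\Omega^2$ \emph{admissible} if $\delta x$ is integer-valued. In that case $\ip{n_q}x$ modulo $1$ does not depend on the choice of $n_q$. The form $h$ is admissible, since $\delta h=\gamma$. Define
\[
\Gamma:=\frac18-\frac D{256}\quad\text{on }\Omega^3,\qquad K:=\beta\,\delta(G-\Gamma)\d=\beta\Big(1-\frac D{16}\Big)^2P^\perp\quad\text{on }\Omega^2 .
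\]
Then $\Gamma\ge\frac1{16}$ and $0\le K\le\beta$. Let $\zeta$ be a centred Gaussian $2$-form with covariance $K$. We have $\delta\zeta=0$ and $\E e^{2\pi i\ip{n_q}\zeta}=e^{-2\pi^2\beta\ip q{(G-\Gamma)q}}$. Therefore the ratio in \eqref{e.decoupling} equals $\E Z(\zeta+h)/\E Z(\zeta)$, where for admissible $x$,
\[
Z(x):=\sum_qe^{-2\pi^2\beta\cE(q)}e^{2\pi i\ip{n_q}x},\qquad\cE(q):=\ip q{\Gamma q}.
\]

\begin{lemma}\label{l.energy}
On $\Z^4$, we have $\cE(\pm\d\1_p)=\frac{23}{64}$ and $K(p,p)=\frac9{64}\beta$. Every other nonzero, finitely supported, closed integer $3$-form satisfies $\cE(q)\ge\frac{67}{128}$.
\end{lemma}

\begin{proof}
View $q$ as a divergence-free integer current on the edges of the dual lattice. Then
\[
256\,\cE(q)=16\|q\|^2+\Xi,\qquad\Xi:=\sum(q(c)+q(c'))^2=8\|q\|^2+2\sum q(c)q(c'),
\]
where the sums run over unordered pairs of parallel dual edges that differ by a unit translation. The first and last nonzero values along a line, in each of the four directions, give $\Xi\ge8$. Hence $256\,\cE(q)\ge136$ when $\|q\|^2\ge8$.

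If $\|q\|^2\le7$, then $q$ is a single cycle of length $4$ or $6$. A cycle of length $6$ has at most $5$ antiparallel pairs of edges, so $\Xi\ge38$ and $256\,\cE(q)\ge134$. A cycle of length $4$ is $\pm\d\1_p$, and then $\Xi=28$ and $256\,\cE(q)=92$.

Finally, $\ip{\d\1_p}{G\d\1_p}=4(G(0)-G(e_1))=\frac12$, so $K(p,p)=\beta(\frac12-\frac{23}{64})$.
\end{proof}

\subsection{Cluster expansion.}
For a series $V(x)=\sum_Xv_X\cos2\pi\ip{n_X}x$ with integer $2$-forms $n_X$, put
\[
\cN_p(V):=\sum_{X:\,n_X(p)\ne0}|v_X|\,\|n_X\|_1^3\,e^{\diam\supp n_X}.
\]
Set $z:=e^{-\frac{23}{32}\pi^2\beta}$ and $\omega_p:=z+e^{-\pi^2\beta/8}e^{-R_p}$.

\begin{proposition}\label{p.potential}
For $\beta$ large enough, on each cube and each torus there is such a series $V=V_\Lambda$, defined on all of $\Omega^2$, with the following properties.
\begin{enumerate}
\item[i)] $\cN_p(V)\le C\omega_p$. Moreover, $V=2z\sum_p\cos2\pi x(p)+V^{\rm rem}$ with
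\[
\cN_p(V^{\rm rem})\le C\big(e^{-\frac{67}{64}\pi^2\beta}+e^{-R_p}\big).
\]
\item[ii)] On a cube, $Z(x)=e^{V(x)}$ for all admissible $x$.
\item[iii)] On a torus, $V$ is invariant under lattice isometries. If $\Lambda_j$ is viewed as a subset of $\T_{2j+2}$, then $\cN_p(V_{\Lambda_j}-V_{\T_{2j+2}})\le Ce^{-R_p}$, with $R_p$ taken relative to $\partial\Lambda_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Say that two $3$-cells are adjacent if their distance is at most $1$. A \emph{polymer} is a nonzero closed integer $3$-form with connected support. The components of a closed form are closed, and $\cE$ is additive over them. So $Z$ is the partition function of a hard-core gas of polymers.

\emph{Choice of $n_q$.} On the dual lattice, a polymer is a sum of cycles of total length $\|q\|_1$. With the free boundary condition there may also be paths with both ends on the boundary, and we close these along the boundary by paths of comparable length. A closed path of length $k$ bounds an integer chain of mass at most $k^2$ inside its bounding box. We can therefore choose $n_q$ with $\|n_q\|_1\le C_0\|q\|_1^2$, supported within distance $C_0\|q\|_1$ of $q$, where $C_0\ge2$ is a constant. We do so with $n_{-q}=-n_q$.

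On $\Z^4$ we make this choice covariant under translations, with $n_{\d\1_p}=\1_p$. In a cube we keep the choice made on $\Z^4$ whenever $q$ is at distance more than $2C_0\|q\|_1$ from the boundary.

\emph{Expansion.} A \emph{cluster} $X$ is a finite multiset of polymers whose union is connected. Let $|X|$, $\cE(X)$ and $n_X$ be the sums of $\|q\|_1$, $\cE(q)$ and $n_q$ over its polymers, and let $\varphi(X)$ be its Ursell coefficient, which equals $1$ for a single polymer.

We use the following form of the convergence criterion (\cite{KP}, \cite[Chapter 5]{FrV}). If weights $w$ satisfy $\sum_{q'\text{ touching }q}|w(q')|e^{\|q'\|_1}\le\|q\|_1$ for all $q$, then the partition function equals $\exp\sum_X\varphi(X)\prod_{q\in X}w(q)$. Moreover, the clusters containing a given cell $c$ contribute at most $\sum_{q\ni c}|w(q)|e^{\|q\|_1}$ to this series in absolute value.

Here $\cE(q)\ge\|q\|_1/16$, and at most $C^k$ polymers with $\|q\|_1=k$ contain a given cell. So for every $b>0$, the criterion applies to the weights $e^{b\|q\|_1-2\pi^2\beta_1\cE(q)}$ for some $\beta_1=\beta_1(b)$. Put $v_X:=\varphi(X)e^{-2\pi^2\beta\cE(X)}$. For $\beta\ge\beta_1$ and $E>0$, we obtain
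\begin{equation}\label{e.KP}
\sum_{X\ni c,\ \cE(X)\ge E}|v_X|e^{b|X|}\le Ce^{-2\pi^2(\beta-\beta_1)E}.
\end{equation}
In a cube, define $V$ as the series with these coefficients. Pairing $X$ with $-X$ gives ii). On $\T_N$, define $V$ by summing over the clusters of $\Z^4$ modulo $(N\Z)^4$ and projecting $n_X$ to the torus.

\emph{Bounds.} Call $X$ \emph{interior} if it lies in the cube at distance more than $2C_0|X|$ from the boundary. Interior clusters give the same terms in the cube and on $\Z^4$. If $n_X(p)\neq0$, then $X$ lies within distance $C|X|$ of $p$, and $\diam\supp n_X\le C|X|$ and $\|n_X\|_1\le C|X|^2$. If in addition $X$ is not interior, then $R_p\le C|X|$.

Fix $b$ large enough for $e^{b|X|}$ to absorb these factors, the factor $e^{R_p}$ for non-interior clusters, and the sum over $c$. We apply \eqref{e.KP} three times.
\begin{itemize}
\item With $E=\frac1{16}$: non-interior clusters contribute at most $Ce^{-\pi^2\beta/8}e^{-R_p}$ to $\cN_p$.
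\item With $E=\frac{23}{64}$: interior clusters, and clusters of $\Z^4$, contribute at most $Cz$.
\item With $E=\frac{67}{128}$: among the latter, those other than $\{\pm\d\1_{p'}\}$ contribute at most $Ce^{-\frac{67}{64}\pi^2\beta}$. This uses Lemma \ref{l.energy} and $2\cdot\frac{23}{64}>\frac{67}{128}$.
\end{itemize}
This proves i) and the bound in iii). Finally, we average $V$ over the $384$ isometries fixing the origin. This preserves the bounds and translation invariance. It also preserves ii), because $Z$ is invariant under these isometries.
\end{proof}

On a cube or a torus, define for $x\in\Omega^2$
\[
U(x)=U_\Lambda(x):=-\log\frac{\E e^{V(\zeta+x)}}{\E e^{V(\zeta)}}.
\]
This function is even, and it is periodic under integer forms. On a cube, we have shown that
\begin{equation}\label{e.WU}
-\log\E_{\beta,\Lambda}[W_\gamma]=\frac{\|h_\gamma^\Lambda\|^2}{2\beta}+U(h^\Lambda_\gamma).
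\end{equation}
By Proposition \ref{p.potential} i), for $k\le3$,
\begin{equation}\label{e.derV}
\sup|\partial_{p_1}\cdots\partial_{p_k}V|\le C\omega_{p_1}e^{-\diam\{p_1,\dots,p_k\}}.
\end{equation}
Hence, if $A$ is a value of $\nabla^2V$ or an average of such values, then for $\beta$ large,
\begin{equation}\label{e.A}
\|Au\|\le C\|\omega u\|\qquad\text{and}\qquad\|A\|\le\frac1{2\beta}.
\end{equation}

\section{Langevin dynamics}\label{s.dynamics}

Let $\Lambda$ be a cube or a torus, and let $B$ be a two-sided Brownian motion in $\Omega^2$. Set
\[
\zeta_t:=\sqrt2\int_{-\infty}^te^{-(t-s)}K^{1/2}dB_s,\qquad(\cS f)_t:=\int_0^\infty e^{-s}f_{t-s}\,ds .
\]
Each $\zeta_t$ has covariance $K$. By \eqref{e.A}, the map $y\mapsto K\cS\nabla V(x+\zeta+y)$ is a $\frac12$-contraction on bounded continuous paths. So the equation
\begin{equation}\label{e.fixed}
\phi^x=x+\zeta+K\cS\nabla V(\phi^x)
\end{equation}
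has a unique solution. By the implicit function theorem, it is twice continuously differentiable under bounded continuous perturbations of $x+\zeta$.

The process $\phi^x$ is stationary and adapted, and it solves
\[
d\phi=(x-\phi+K\nabla V(\phi))\,dt+\sqrt2K^{1/2}dB.
\]
This diffusion on $x+\Ran K$ is contracting. It is reversible for the measure $\nu_x$ obtained by tilting the law of $x+\zeta_0$ by $e^V$. Hence $\phi^x_t$ has law $\nu_x$. We omit the time index inside expectations.

Put $A_t:=\nabla^2V(\phi_t^x)$, and define the following operators on processes by their Neumann series:
\[
\cT:=(1-K\cS A)^{-1},\qquad\cT^\sharp:=(1-AK\cS)^{-1}=1+A\cT K\cS .
\]
Note that $A\cT=\cT^\sharp A$. By \eqref{e.fixed}, a variation $\dot x+\dot\zeta$ produces the variation $\dot\phi=\cT(\dot x+\dot\zeta)$.

\begin{lemma}\label{l.basic}
We have $\nabla U(x)=-\E\nabla V(\phi^x)$ and $\nabla^2U(x)a=-\E[A\cT a]$. Moreover,
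\begin{gather}
|U(x)-U(y)|\le(\|x\|+\|y\|)\|x-y\|,\label{e.lip}\\
\|\ip u{\nabla V(\phi^0)}\|_{L^2}\le C\sqrt\beta\,\|\omega u\|.\label{e.BL}
\end{gather}
\end{lemma}

\begin{proof}
The two formulas follow by differentiation. They give $\|\nabla^2U\|\le2\sup\|A\|\le1$. Since $\nabla U(0)=0$, we get \eqref{e.lip}.

On $\Ran K$, minus the log-density of $\nu_0$ has Hessian at least $\frac1{2\beta}$. The Brascamp--Lieb inequality \cite{BL} then gives $\operatorname{Var}_{\nu_0}F\le2\beta\int\|\nabla F\|^2d\nu_0$. Take $F=\ip u{\nabla V}$, which is odd and hence centred, and use \eqref{e.A}.
\end{proof}

\section{Proof of the sharp spin-wave correction}\label{s.sharp}

\begin{proposition}\label{p.first}
For $\beta$ large enough, on any cube or torus and for all $x\in\Omega^2$,
\[
\Big|U(x)-2e^{-\pi^2\beta}\sum_p\big(1-\cos2\pi x(p)\big)\Big|\le C\sum_p\big(e^{-(\pi^2+\frac13)\beta}+R_p^{-2}\big)\big(1-\cos2\pi x(p)\big).
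\]
\end{proposition}

\begin{proof}
By periodicity, we may assume that $|x(p)|\le\frac12$ for all $p$. Then $8x(p)^2\le1-\cos2\pi x(p)$, so it is enough to bound the errors with $x(p)^2$ on the right-hand side.

For $s\in[0,1]$, let $y:=\phi^{sx}-\phi^0-sx$. By \eqref{e.fixed}, $y=K\cS\bar A(sx+y)$, where $\bar A$ is an average of Hessians of $V$. So \eqref{e.A} gives $\sup_t\|y_t\|\le C\beta\|\omega x\|$, and then
\[
|\ip x{\nabla V(\phi^{sx})-\nabla V(\phi^0+sx)}|\le C\beta\|\omega x\|^2 .
\]
Integrating the formula for $\nabla U$ over $s$, we get
\[
U(x)=\E[V(\phi^0)-V(\phi^0+x)]+O(\beta\|\omega x\|^2).
\]
This error is acceptable, since $z^2=e^{-\frac{23}{16}\pi^2\beta}$. As the law of $\phi^0$ is symmetric,
\[
\E[V(\phi^0)-V(\phi^0+x)]=\sum_Xv_X\,\E\big[\cos2\pi\ip{n_X}{\phi^0}\big]\,\big(1-\cos2\pi\ip{n_X}x\big).
\]
We have $1-\cos2\pi\ip nx\le2\pi^2\|n\|_1\sum_p|n(p)|x(p)^2$. So the terms of $V^{\rm rem}$ contribute at most $C\sum_p\cN_p(V^{\rm rem})x(p)^2$. This is acceptable because $\frac3{64}\pi^2>\frac13$.

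It remains to compute the coefficient $2z\,\E\cos2\pi\phi^0(p)$ of $1-\cos2\pi x(p)$. We have $\phi^0(p)-\zeta(p)=\cS\ip{K\1_p}{\nabla V(\phi^0)}$. By \eqref{e.BL} and Lemma \ref{l.local},
\[
\|\phi^0(p)-\zeta(p)\|_{L^2}\le C\sqrt\beta\,\|\omega K\1_p\|\le C\beta^{3/2}(z+R_p^{-2}).
\]
By Lemmas \ref{l.local} and \ref{l.energy},
\[
\E\cos2\pi\zeta(p)=e^{-2\pi^2K(p,p)}=e^{-\frac9{32}\pi^2\beta}+O(\beta R_p^{-2}).
\]
Since $ze^{-\frac9{32}\pi^2\beta}=e^{-\pi^2\beta}$, the coefficient equals $2e^{-\pi^2\beta}+O(\beta^{3/2}z^2+R_p^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sharp}]
For a cube, combine \eqref{e.WU} with Proposition \ref{p.first}. Lemma \ref{l.local} gives
\begin{equation}\label{e.hconv}
\|h_\gamma^\Lambda-h_\gamma\|\le C\sum_p|\Sigma(p)|R_p^{-2}.
\end{equation}
So $h_\gamma^{\Lambda_j}\to h_\gamma$ in $\ell^2$, and the estimate passes to the limit $j\to\infty$.
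\end{proof}

\begin{proof}[Proof of Corollary \ref{c.guth}]
For a good rectangle, \eqref{e.hconv} gives $\|h^\Lambda_\gamma-h_\gamma\|^2\le C(H/L)^2=o(|\gamma|)$. The map $x\mapsto(\sum_p(1-\cos2\pi x(p)))^{1/2}$ is Lipschitz on $\ell^2$. Hence the conclusions of Lemma \ref{l.field} hold for $h^\Lambda_\gamma$, and its first claim also gives $\sum_pR_p^{-2}h_\gamma^\Lambda(p)^2=o(|\gamma|)$. The formula now follows from Theorem \ref{t.sharp}.

The formula implies the last assertion for large $\beta$. On a bounded interval of $\beta\ge1$, that assertion follows from \eqref{e.GS} by decreasing $c$.
\end{proof}

\section{Pointwise bounds on the response}\label{s.response}

From now on we fix $\eta=\eps/2\in(0,\frac14)$, write $g:=g_{4-\eta}$, and take $\beta\ge\beta_0(\eps)$. Unless stated otherwise, we work on $\T_N$. Constants may depend on $\eta$ and $\beta$, but never on $N$.

\subsection{The resolvent.}
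We call an operator $T$ on processes \emph{dominated} if there is a deterministic probability measure $\tau$ on $[0,\infty)$ such that
\[
|(Tf)_t|\le C\int g*|f_{t-s}|\,\tau(ds)\qquad\text{pointwise.}
\]
By Minkowski's inequality, the bound $\sup_t\|f_t(p)\|_{L^2}\le u(p)$ for all $p$ then implies $\|(Tf)_t(p)\|_{L^2}\le C(g*u)(p)$.

\begin{lemma}\label{l.dom}
Let $(A_t)$ be any measurable family of averages of Hessians of $V$. Then $\cT$, $\cT K\cS$ and $\cT^\sharp$ are dominated.
\end{lemma}

\begin{proof}
In this proof, constants do not depend on $\beta$. By \eqref{e.green}, the kernel of $K$ is bounded by $C\beta g_4$ and its gradient by $C\beta g_5$. Also $\|K\|\le\beta$. By the Calder\'on--Zygmund theorem on doubling spaces \cite{CW}, $K$ has norm at most $C_s\beta$ on $\ell^s$ for each $1<s<\infty$, uniformly in $N$.

We now insert a power weight, as in \cite{Stein}. Fix $s>4/\eta$ and a plaquette $p_0$, and let $w(p):=1/g(p,p_0)$. The kernel of $wKw^{-1}-K$ is bounded by $C\beta g_4(p,p')|w(p)/w(p')-1|$. Consider the shells $S_k=\{p:2^k\le1+|p-p_0|<2^{k+1}\}$, which have at most $C2^{4k}$ elements. We bound the $\ell^s$ norm of the block from $S_l$ to $S_k$.
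\begin{itemize}
\item If $|k-l|\le1$, its entries are at most $C\beta2^{-k}g_3$. Row and column sums, and hence the norm, are at most $C\beta$.
\item If $l\le k-2$, its entries are at most $C\beta2^{-4k}2^{(4-\eta)(k-l)}$. Multiplying by $|S_k|^{1/s}|S_l|^{1-1/s}$, the norm is at most $C\beta2^{-(\eta-4/s)(k-l)}$.
\item If $l\ge k+2$, its entries are at most $C\beta2^{-4l}$, and the norm is at most $C\beta2^{-4(l-k)/s}$.
\end{itemize}
These bounds are summable in $k-l$, so $\|wKw^{-1}\|_{s\to s}\le C\beta$. By \eqref{e.derV}, we also have $\|wA_tw^{-1}\|_{s\to s}\le Ce^{-\pi^2\beta/8}$. Take $\beta$ so large that the product of these two bounds is at most $\frac12$. Applying a product of matrices to $\1_{p_0}$, we find
\[
|(KA_{t_1}\cdots KA_{t_n})(p,p_0)|\le2^{-n}g(p,p_0)\qquad\text{for all }t_1,\dots,t_n .
\]
The operator $(K\cS A)^n$ is an average of such products, applied to $f_{t-s}$, where $s$ is a sum of $n$ independent exponential variables. Summing over $n$ shows that $\cT$ is dominated. The other two operators are treated in the same way.
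\end{proof}

\subsection{Second-order response.}
Let $a$ be a fixed $2$-form and $\psi=\cT a$, so that $\psi=a+K\cS A\psi$. Under a variation $\dot\phi$ of $\phi$, we have $(A\psi)^{\cdot}=\dot A\psi+AK\cS(A\psi)^\cdot$. Together with \eqref{e.derV}, this gives
\begin{equation}\label{e.variation}
(A\psi)^\cdot=\cT^\sharp\dot A\psi,\qquad|\dot A\psi|\le C\,\widetilde{\dot\phi}\ \widetilde\psi,\qquad\text{where }\ \widetilde u(p):=\sum_{p'}e^{-|p-p'|/2}|u(p')|.
\end{equation}
Note that $\widetilde{g*|u|}\le Cg*|u|$. Combining Lemma \ref{l.basic}, Lemma \ref{l.dom} and \eqref{e.variation}, we obtain for all $x,a,b,c\in\Omega^2$
\begin{equation}\label{e.third}
|\nabla^3U(x)[a,b,c]|\le C\sum_p(g*|a|)(p)\,(g*|b|)(p)\,(g*|c|)(p).
\end{equation}

\subsection{From the cube to the torus.}

\begin{lemma}\label{l.compare}
For every loop $\gamma$ and for both boundary conditions, as $j\to\infty$ with $N=2j+2$,
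\[
U_{\Lambda_j}(h_\gamma^{\Lambda_j})-U_{\T_N}(h_\gamma^{\T_N})\to0\qquad\text{and}\qquad\|h_\gamma^{\T_N}\|\to\|h_\gamma\|.
\]
\end{lemma}

\begin{proof}
Embed $\Lambda_j$ in $\T_N$. Unprimed objects refer to the cube and are extended by $0$, primed objects refer to the torus, and $R_p$ is taken relative to $\partial\Lambda_j$. Let $\phi$ and $\phi'$ solve \eqref{e.fixed} with $x=0$ and the same Brownian motion. Subtracting the two equations gives
\[
\phi-\phi'=\cT\Big[\zeta-\zeta'+(K-K')\cS\nabla V(\phi)\Big]+\cT K'\cS\Big[(\nabla V-\nabla V')(\phi)\Big],
\]
where $\cT$ is built from $K'$ and from the average of $\nabla^2V'$ between $\phi'$ and $\phi$.

At a plaquette $p$, both brackets have $L^2$ norm at most $CR_p^{-2}$. For the first bracket this follows from Lemma \ref{l.local} and \eqref{e.BL}, and for the second from Proposition \ref{p.potential} iii). The plaquettes with $r\le R_{p'}<r+1$ lie along a bounded number of three-dimensional faces. So Lemma \ref{l.dom} gives
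\begin{equation}\label{e.coupling}
\|\phi(p)-\phi'(p)\|_{L^2}\le C\sum_{r\ge1}r^{-2}(1+|r-R_p|)^{-1+\eta}\le CR_p^{-1/2}.
\end{equation}

Let $x$ be finitely supported. Then $e^{-U(x)}=\E\exp(V(\phi+x)-V(\phi))$, and likewise on the torus. The exponent is bounded by $C\|x\|_1$, and its derivative in $\phi(p)$ is at most $C\widetilde x(p)$. Replacing $V$ by $V'$ changes it by at most $C\sum_pe^{-R_p}|x(p)|$. Hence \eqref{e.coupling} gives $U(x)-U'(x)\to0$.

By Lemma \ref{l.local}, both $h_\gamma^{\Lambda_j}$ and $h_\gamma^{\T_N}$ converge to $h_\gamma$ in $\ell^2$. (The constant part of $\Sigma$ on the torus has norm $O(N^{-2})$.) We conclude by approximating $h_\gamma$ with finitely supported forms and using \eqref{e.lip}.
\end{proof}

\section{The effective temperature}\label{s.eff}

We remain on $\T_N$. In the first two subsections, $A$ and $\cT$ are taken at $x=0$, and $Q:=\nabla^2U(0)=-\E[A\cT]$.

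\subsection{The corrector.}
For each of the six plaquette orientations $i$, let $\be^i$ be the form equal to $1$ on plaquettes of orientation $i$ and to $0$ on the others. Since $Q$ commutes with translations, it preserves constant forms. Given two distinct orientations, some coordinate reflection changes the sign of one and not of the other. Permutations of the coordinates exchange all orientations. Therefore $Q\be^i=\lambda_N\be^i$ for a single number $\lambda_N$. Applying Proposition \ref{p.first} to $t\be^i$ and letting $t\to0$, we get, with an absolute implicit constant,
\begin{equation}\label{e.lambda}
\lambda_N=8\pi^2e^{-\pi^2\beta}+O\big(e^{-(\pi^2+\frac13)\beta}+N^{-2}\big).
\end{equation}
Define
\[
\Theta^i:=\cT\be^i,\qquad f^i:=A\Theta^i+\lambda_N\be^i .
\]
Then $\E f^i=0$. Since $K\be^i=0$, we have $\Theta^i=\be^i+K\cS f^i$. Also $\sup_t\|\Theta^i_t\|\le2\|\be^i\|$, so translation invariance gives
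\begin{equation}\label{e.theta}
\|\Theta^i_t(p)\|_{L^2}\le2 .
\end{equation}

\begin{lemma}\label{l.flux}
For every $u\in\Omega^2$, we have $\|\ip u{f^i_t}\|_{L^2}\le C\|g*g*|u|\|$.
\end{lemma}

\begin{proof}
Let $F=\ip u{f^i_0}$. Shift $B$ in the Cameron--Martin direction $\int b_s\,ds$, where $\int\|b_s\|^2ds\le1$, and put $m(p):=\sup_t|\dot\zeta_t(p)|$. By Cauchy--Schwarz, $m(p)^2\le\int|(K^{1/2}b_s)(p)|^2ds$. Hence $\|m\|^2\le\beta$.

Lemma \ref{l.dom} gives $|\dot\phi|\le Cg*m$. Let $Y(p):=\int\widetilde{\Theta^i_{-s}}(p)\,\tau(ds)$, where $\tau$ is the measure associated with $\cT^\sharp$. By \eqref{e.variation},
\[
|\dot F|\le C\sum_p(g*|u|)(p)\,(g*m)(p)\,Y(p)\le C\big\|g*\big(Y\,(g*|u|)\big)\big\| .
\]
The right-hand side does not depend on $b$, so it bounds the Cameron--Martin gradient of $F$. By \eqref{e.theta}, $\|Y(p)\|_{L^2}\le C$. The Gaussian Poincar\'e inequality, followed by Minkowski's inequality, gives the claim.
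\end{proof}

\subsection{Two-scale expansion.}
For an edge $e$, let $h_e:=\d G\1_e$. By \eqref{e.green}, $|h_e|\le Cg_3(\cdot,e)$.

\begin{proposition}\label{p.twoscale}
For all edges $e,e'$, we have $|\ip{h_{e'}}{(Q-\lambda_N)h_e}|\le Cg_{3-2\eta}(e,e')$.
\end{proposition}

\begin{proof}
Write $a=h_e$. Since $\d a=0$, we have $Ka=0$. Let $a_i(p)$ be the value of $a$ on the plaquette of orientation $i$ that has the same lowest corner as $p$. Viewing $a_i$ as a multiplication operator, we have $a=\sum_ia_i\be^i$. Define
\[
\psi:=\sum_ia_i\Theta^i,\qquad r_1:=\sum_i[A,a_i]\Theta^i,\qquad r_2:=\sum_i[K,a_i]\cS f^i .
\]
Then $A\psi=\sum_ia_if^i-\lambda_Na+r_1$. Using $Ka=0$ and $K\cS f^i=\Theta^i-\be^i$, we find
\[
K\cS A\psi=\psi-a+r_2+K\cS r_1 .
\]
Hence $\cT a=\psi+\cT(r_2+K\cS r_1)$. Apply $A$ and take expectations. Since $\E f^i=0$,
\begin{equation}\label{e.twoscale}
(Q-\lambda_N)a=-\E\big[\cT^\sharp(r_1+Ar_2)\big].
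\end{equation}

We claim that for all $p,p'$,
\begin{equation}\label{e.increment}
g_4(p,p')\,|a_i(p')-a_i(p)|\le Cg_4(p,e)\big(g_3(p',p)+g_3(p',e)\big).
\end{equation}
If $|p-p'|\le|p-e|/2$, this follows from the bound $|\nabla a_i|\le Cg_4(\cdot,e)$. Otherwise it follows from $|a_i|\le Cg_3(\cdot,e)$.

By \eqref{e.derV}, \eqref{e.theta} and \eqref{e.increment}, we have $\|r_1(p)\|_{L^2}\le Cg_4(p,e)$. Next, $r_2(p)=\sum_i\cS\ip{u_i}{f^i}$, where $u_i(p')=K(p,p')(a_i(p')-a_i(p))$. The right-hand side of \eqref{e.increment} bounds $|u_i|$ up to a constant. Now $g*g*g_3\le Cg_{3-2\eta}$, and this function is square-summable because $\eta<\frac12$. So Lemma \ref{l.flux} gives $\|r_2(p)\|_{L^2}\le Cg_4(p,e)$.

Inserting these bounds in \eqref{e.twoscale} and using $g_4\le g$, Lemma \ref{l.dom} and \eqref{e.conv}, we get $|(Q-\lambda_N)a|\le Cg_{4-2\eta}(\cdot,e)$. Pairing with $h_{e'}$ and using \eqref{e.conv} once more concludes the proof.
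\end{proof}

\subsection{The remainder is quasi-local.}
For a real $1$-form $J$, not necessarily divergence-free, set
\[
\cR_N(J):=U(\d GJ)-\frac{\lambda_N}2\|\d GJ\|^2,\qquad\|J\|_*:=\sup_{e,\ r\ge1}\ \frac1r\sum_{|e'-e|\le r}|J(e')| .
\]

\begin{proposition}\label{p.quasilocal}
For all $J$ and all edges $e,e'$,
\[
|\partial_e\partial_{e'}\cR_N(J)|\le C(1+\|J\|_*)\,g_{3-\eps}(e,e').
\]
\end{proposition}

\begin{proof}
We have
\[
\partial_e\partial_{e'}\cR_N(J)=\ip{h_{e'}}{(Q-\lambda_N)h_e}+\int_0^1\nabla^3U(s\,\d GJ)[h_e,h_{e'},\d GJ]\,ds .
\]
Proposition \ref{p.twoscale} bounds the first term. By \eqref{e.third} and \eqref{e.conv}, the second is at most
\[
C\sum_{e''}|J(e'')|\sum_pg_{3-\eta}(p,e)\,g_{3-\eta}(p,e')\,g_{3-\eta}(p,e'').
\]
Every $p$ is at distance at least $|e-e'|/2$ from $e$ or from $e'$. So the sum over $p$ is at most
\[
Cg_{3-\eta}(e,e')\big(g_{2-2\eta}(e,e'')+g_{2-2\eta}(e',e'')\big).
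\]
Since $2-2\eta>1$, summing the bracket against $|J(e'')|$ gives at most $C\|J\|_*$.
\end{proof}

\section{Proof of the expansion and of Coulomb's law}\label{s.final}

\subsection{Infinite volume.}
By \eqref{e.lip} and \eqref{e.green}, $|\cR_N(J)|\le C\|J\|_1^2$. Choose a subsequence of $N=2j+2$ along which $\lambda_N\to\lambda$, and $\cR_N(J)\to\cR(J)$ for every finitely supported integer $1$-form $J$ on $\Z^4$. Define $1/\beff:=1/\beta+\lambda$. Then \eqref{e.beff} follows from \eqref{e.lambda}.

By \eqref{e.WU} and Lemma \ref{l.compare}, the Wilson loop expectations have the same limit for both boundary conditions, and every loop satisfies
\begin{equation}\label{e.exact}
-\log\E_\beta[W_\gamma]=\frac{\ip\gamma{G\gamma}}{2\beff}+\cR(\gamma).
\end{equation}
The functional $\cR$ is invariant under lattice isometries, and $\cR(0)=0$. Integrating Proposition \ref{p.quasilocal} twice and passing to the limit, we get
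\begin{multline}\label{e.mixed}
|\cR(J_0+J_1+J_2)-\cR(J_0+J_1)-\cR(J_0+J_2)+\cR(J_0)|\\
\le C\Big(1+\sum_{i=0}^2\|J_i\|_*\Big)I(J_1,J_2),
\end{multline}
where $I(J_1,J_2):=\sum_{e,e'}|J_1(e)||J_2(e')|\,g_{3-\eps}(e,e')$. A union of $M$ straight segments has $\|J\|_*\le CM$.

\subsection{Proof of Theorem \ref{t.expansion}.}
We treat segments, then corners, then polygons.

\emph{Segments.} Let $\rho(k)$ be the value of $\cR$ on a straight segment of length $k$. Apply \eqref{e.mixed} with $J_0$ such a segment and $J_1,J_2$ the two edges that extend it. This gives $|\rho(k+2)-2\rho(k+1)+\rho(k)|\le Ck^{-3+\eps}$. Summing twice, there are constants $\sigma$ and $\kappa_1$ such that
\begin{equation}\label{e.segment}
\rho(k)=\sigma k+\kappa_1+O(k^{-1+\eps}).
\end{equation}

\emph{Corners.} Let $\rho(k,l)$ be the value of $\cR$ on a path made of two perpendicular arms of lengths $k$ and $l$. All such paths are isometric. Put $\chi(k,l):=\rho(k,l)-\rho(k)-\rho(l)$. Apply \eqref{e.mixed} with $J_0$ the first arm, $J_1$ the edge that extends its free end, and $J_2$ the second arm. This gives $|\chi(k+1,l)-\chi(k,l)|\le Ck^{-2+\eps}$, and the same bound holds with the two arms exchanged. Hence there is a constant $\kappa_2$ such that
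\begin{equation}\label{e.corner}
\chi(k,l)=\kappa_2+O(\min(k,l)^{-1+\eps}).
\end{equation}

\emph{Polygons.} Let $s_1,\dots,s_M$ be the sides of $\gamma$, indexed cyclically. We have $M\ge4$, so the two neighbours of a side are not consecutive, and each side has length at least $\ell$. By inclusion--exclusion,
\[
\cR(\gamma)=\sum_{Y\subset\{1,\dots,M\}}\widehat\cR(Y),\qquad\widehat\cR(Y):=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}\,\cR\Big(\sum_{i\in Y'}s_i\Big).
\]
Single sides give $\rho(|s_i|)$, and pairs of consecutive sides give $\chi(|s_i|,|s_{i+1}|)$. Any other nonempty $Y$ contains two non-consecutive sides $s_i$ and $s_{i'}$. In that case $\widehat\cR(Y)$ is a signed sum of at most $2^M$ mixed differences \eqref{e.mixed} with $J_1=s_i$ and $J_2=s_{i'}$, and $I(s_i,s_{i'})\le C|\gamma|\ell^{-2+\eps}$. With \eqref{e.segment} and \eqref{e.corner}, this gives
\[
\cR(\gamma)=\sigma|\gamma|+(\kappa_1+\kappa_2)M+O_M(|\gamma|\ell^{-2+\eps}).
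\]
By \eqref{e.exact}, this is \eqref{e.expansion} with $\kappa=\kappa_1+\kappa_2$. The three constants do not depend on the subsequence or on $\eps$. Indeed, $\beff$ and $\sigma$ are determined by Corollary \ref{c.coulomb} ii), proved next, and $\kappa$ is then determined by large squares. \qed

\subsection{Proof of Corollary \ref{c.coulomb}.}
The convergence in i) follows from \eqref{e.expansion} and Lemma \ref{l.field}. Corollary \ref{c.guth}, applied to squares, gives the value of $\mu$.

For ii), fix $L$, and let $J_H$ be the union of the two sides of length $H$. By \eqref{e.mixed}, the second differences of $H\mapsto\cR(J_H)$ are $O(H^{-3+\eps})$. So $\cR(J_H)/H$ converges. By \eqref{e.mixed} and \eqref{e.segment}, adding the other two sides changes $\cR$ by $O(L)$, uniformly in $H$. On the other hand,
\[
\lim_{H\to\infty}\frac1H\ip{\gamma_{L,H}}{G\gamma_{L,H}}=2\big(G_3(0)-G_3(Le_1)\big).
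\]
So the limit in ii) exists, by \eqref{e.exact}. By \eqref{e.expansion} with $\ell=L$, it equals
\[
\frac{\CG-G_3(Le_1)}{\beff}+2\sigma+O(L^{-2+\eps})=2\mu-\frac1{4\pi\beff L}+O(L^{-2+\eps}).
\]
This concludes the proof. \qed

\section{Concluding remarks}

\begin{remark}
One effective temperature is not enough to describe large Wilson loops. By \eqref{e.beff} and Corollary \ref{c.coulomb} i),
\[
\sigma=-\big(4\pi^2\CG-2\Cm\big)e^{-\pi^2\beta}\big(1+O(e^{-\beta/3})\big).
\]
This is strictly negative for large $\beta$, because $1-\cos t<t^2/2$ for $t\neq0$. The perimeter rate is therefore strictly smaller than the Gaussian rate $\CG/(2\beff)$ at the temperature that governs the Coulomb force.
\end{remark}

\begin{remark}
Correlations between loops need no assumption on corners. By \eqref{e.exact} and \eqref{e.mixed}, any two loops satisfy
\[
\log\frac{\E_\beta[W_\gamma W_{\gamma'}]}{\E_\beta[W_\gamma]\,\E_\beta[W_{\gamma'}]}=-\frac{\ip\gamma{G\gamma'}}{\beff}+O\big((1+\|\gamma\|_*+\|\gamma'\|_*)\,I(\gamma,\gamma')\big).
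\]
If the lengths and the mutual distance are of order $L$, and $\|\gamma\|_*$ and $\|\gamma'\|_*$ stay bounded, the error is $O(L^{-1+\eps})$. These correlations are thus asymptotically those of the free Maxwell field at $\beff$.
\end{remark}

\begin{remark}
Apart from the upper bound in Corollary \ref{c.guth}, our results require $\beta$ to be large. Some restriction is necessary, since an area law holds at small $\beta$, but we do not prove that Coulomb's law holds in the whole deconfined phase. We do not treat the Wilson action, and we do not claim that the error $L^{-2+\eps}$ is optimal.
\end{remark}

\begin{thebibliography}{BMK77}

\bibitem[BMK77]{BMK} T. Banks, R. Myerson and J. Kogut. Phase transitions in Abelian lattice gauge theories. \emph{Nuclear Phys. B} 129, 1977.

\bibitem[BL76]{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22, 1976.

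\bibitem[Cha20]{Cha} S. Chatterjee. Wilson loops in Ising lattice gauge theory. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem[CW71]{CW} R. Coifman and G. Weiss. \emph{Analyse harmonique non-commutative sur certains espaces homog\`enes}. Lecture Notes in Math. 242, Springer, 1971.

\bibitem[CD24]{CD} J. G. Conlon and M. Dabkowski. Extensions of the Brascamp--Lieb inequality and the dipole gas. arXiv:2412.05122.

\bibitem[CS14]{CS} J. G. Conlon and T. Spencer. A strong central limit theorem for a class of random surfaces. \emph{Comm. Math. Phys.} 325, 2014.

\bibitem[DW20]{DW} P. Dario and W. Wu. Massless phases for the Villain model in $d\ge3$. arXiv:2002.02946.

\bibitem[Dri87]{Driver} B. K. Driver. Convergence of the $U(1)_4$ lattice gauge theory to its continuum limit. \emph{Comm. Math. Phys.} 110, 1987.

\bibitem[FV23]{FV} M. P. Forsstr\"om and F. Viklund. Free energy and quark potential in Ising lattice gauge theory via cluster expansion. arXiv:2304.08286.

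\bibitem[FV17]{FrV} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem[FS82]{FS82} J. Fr\"ohlich and T. Spencer. Massless phases and symmetry restoration in abelian gauge theories and spin systems. \emph{Comm. Math. Phys.} 83, 1982.

\bibitem[FS97]{FuS} T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185, 1997.

\bibitem[GS21]{GS} C. Garban and A. Sep\'ulveda. Improved spin-wave estimate for Wilson loops in $U(1)$ lattice gauge theory. arXiv:2107.04021.

\bibitem[GNO14]{GNO} A. Gloria, S. Neukamm and F. Otto. An optimal quantitative two-scale expansion in stochastic homogenization of discrete elliptic equations. \emph{ESAIM Math. Model. Numer. Anal.} 48, 2014.

\bibitem[Gut80]{Guth} A. H. Guth. Existence proof of a nonconfining phase in four-dimensional $U(1)$ lattice gauge theory. \emph{Phys. Rev. D} 21, 1980.

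\bibitem[KP86]{KP} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103, 1986.

\bibitem[LL10]{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem[NS97]{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.

\bibitem[Ste57]{Stein} E. M. Stein. Note on singular integrals. \emph{Proc. Amer. Math. Soc.} 8, 1957.

\end{thebibliography}

\end{document}
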